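\documentclass[11pt]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{fullpage}

\def\C{{\mathbf C}}
\def\R{{\mathbf R}}
\def\Q{{\mathbf Q}}
\def\Z{{\mathbf Z}}
\def\A{{\mathbf A}}
\def\HH{{\mathbf H}}
\def\NN{{\mathbf N}}
\def\cS{{\mathcal S}}
\def\cK{{\mathcal K}}
\def\cW{{\mathcal W}}
\def\cO{{\mathcal O}}
\def\od{{\mathrm o}}
\def\ev{{\mathrm e}}
\def\reg{{\mathrm{reg}}}
\def\Std{{\mathrm{Std}}}
\newcommand{\tp}[1]{{}^t #1}
\newcommand{\mm}[4]{\left(\begin{smallmatrix} #1 & #2\\ #3 & #4\end{smallmatrix}\right)}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Nm}{N}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Gal}{Gal}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\begin{document}
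\title{A $\GL_2$ twist of the Bump--Friedberg integral and $L$-functions of type $E_9$ and $E_{10}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi$ be a cuspidal representation of $\GL_8$ or $\GL_9$ over an arbitrary number field. Let $\tau$ be a cuspidal representation of $\GL_2$ whose local components are all principal series, such as a Maass form of level one. We prove that the partial $\wedge^2\times\Std$ $L$-function of $\pi\times\tau$ continues meromorphically, has finitely many poles, and satisfies a functional equation. These are the first two members of this series that lie outside the Langlands--Shahidi list. The proof simultaneously unfolds two copies of the two-variable integral of Bump and Friedberg, twisted by idele characters that are not automorphic. It applies to $\GL_n$ whenever $\tau$ has base change to all extensions of degree at most $n/2$.
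\end{abstract}

\maketitle

\section{Introduction}

Bump and Friedberg \cite{bf} found an integral in two complex variables for the product of the standard and exterior square $L$-functions of $\GL_n$. Multivariate integrals on symplectic groups are due to Bump, Friedberg, and Ginzburg \cite{bfg}, and Pollack and Shah \cite{ps} gave one on $\GL_2\times\GSp_4$. In these examples each factor of the product can also be reached by a construction in one variable. We use a multivariate integral to continue a new $L$-function. The idea is to turn two copies of one $L$-function, at independent arguments, into its twist by a cusp form on $\GL_2$.

Let $F$ be a number field, and let $\pi$ and $\tau$ be unitary cuspidal automorphic representations of $\GL_n(\A)$ and $\GL_2(\A)$. Let $S$ be a finite set containing the Archimedean places and the places where $F/\Q$, $\pi$, or $\tau$ ramifies. We study the Euler product
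\[L^S(s,\pi\times\tau,\wedge^2\times\Std)\]
of degree $n(n-1)$. For $n=5,6,7$ it occurs in the constant term of an Eisenstein series on $E_{n+1}$, and was continued in this way by Langlands \cite{lan} and Shahidi \cite{sha}. For $n=8$ and $n=9$ one would need the affine group $E_9$ and the hyperbolic group $E_{10}$. The method does not carry over directly to such groups \cite{sha2}; see Garland \cite{gar} for a proposed extension to loop groups. Getz, Gu, Hsu, and Leslie \cite{gghl} use multivariate integrals to approach other $L$-functions outside the Langlands--Shahidi list, subject to a conjectural Poisson summation formula.

Our main result treats these two cases. Its functional equation is written out in Theorem \ref{thm:main}.

\begin{theorem}\label{thm:A}
Let $F$ be any number field and let $n=8$ or $9$. Suppose that every local component of $\tau$ is an irreducible principal series. Then $L^S(s,\pi\times\tau,\wedge^2\times\Std)$ extends to a meromorphic function on $\C$ with finitely many poles. It satisfies a functional equation relating it to $L^S(1-s,\widetilde\pi\times\widetilde\tau,\wedge^2\times\Std)$.
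\end{theorem}

There is no hypothesis on $\pi$, and neither representation need be algebraic. The hypothesis on $\tau$ holds for every everywhere unramified form, and for every Maass newform over $\Q$ with primitive nebentypus.

Say that $\tau$ \emph{has base change} to an extension $E/F$ if there is an isobaric automorphic representation $\tau_E$ of $\GL_2(\A_E)$ whose parameter at every place is the restriction of that of $\tau$. Theorem \ref{thm:A} follows from the next statement and the existence of base change in degree at most four (Proposition \ref{prop:bc}).

\begin{theorem}\label{thm:B}
Let $n\ge 2$. Suppose that every local component of $\tau$ is an irreducible principal series, and that $\tau$ has base change to every extension of $F$ of degree at most $n/2$. Then the conclusions of Theorem \ref{thm:A} hold for every $\pi$ on $\GL_n$.
\end{theorem}

These results stop short of the full conjecture for this series. For $n\ge10$ the method requires base change along non-solvable quintic extensions. We do not treat $\tau$ with a discrete series component, and we do not locate the finitely many poles.

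\subsection{Heuristic analysis of the integral}

The following discussion is only motivation. Write $\tau_v=\chi_{1,v}\times\chi_{2,v}$, and put $\chi_i=\prod_v\chi_{i,v}$. These are quasi-characters of $\A^\times$. Their product is automorphic, but neither one is. Nevertheless,
\[L^S(s,\pi\times\tau,\wedge^2\times\Std)=L^S(s,\pi,\wedge^2\otimes\chi_1)\,L^S(s,\pi,\wedge^2\otimes\chi_2).\]
Pretend that the $\chi_i$ are automorphic. Integrate the automorphic kernel of $\GL_n$ in each of its two variables against a Bump--Friedberg Eisenstein series, using $\chi_1$ in the first and $\chi_2$ in the second. The result can be evaluated in two ways.
\begin{enumerate}
\item Unfolding each variable to the Whittaker model gives a sum over $\pi$ in which the product above appears.
\item The geometric expansion gives a sum over double cosets. A general double coset has stabilizer $E^\times$ for an \'etale algebra $E$. Its contribution is the Fourier expansion of the Eisenstein series on $\GL_2(\A_E)$ induced from $\chi_1\circ\Nm$ and $\chi_2\circ\Nm$.
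\end{enumerate}
Both expressions still make sense for our $\chi_i$, and the Eisenstein series in (2) becomes $\tau_E$. The automorphy of $\tau_E$ gives (2) a functional equation. What is lost is the integral that proved (1) and (2) equal.

\subsection{A simultaneous unfolding and application to the poles}

We recover the equality by unfolding the two variables together, one column at a time. Each step then consists of two Poisson summations. Separately they are not valid, but together they are the Voronoi formula for $\tau$ over an \'etale algebra. This gives Theorem \ref{thm:unfold}. Singular terms are removed by support conditions at auxiliary places. The main local task, carried out in Proposition \ref{prop:aux}, is to show that these conditions do not annihilate $\pi$. Varying the auxiliary places shows that the poles are finite in number.

Several ingredients come from earlier work. Replacing the parameter of an Eisenstein series by the Satake parameters of a cusp form is the device behind Ikeda's lifting \cite{ike}. Induction on the rank through partial Fourier transforms is used by Jacquet \cite{jac}, Zhang \cite{zha}, and Beuzart-Plessis \cite{bp}. Herman \cite{her} and Sakellaridis \cite{sak} obtain analytic properties of $L$-functions by applying summation formulas to the geometric side of the Kuznetsov formula. We isolate $\pi$ with the multipliers of Beuzart-Plessis, Liu, Zhang, and Zhu \cite{blzz}. Quartic base change combines a result of Wang \cite{wang} with an argument of Tunnell \cite{tun}.

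Section \ref{sec:unfold} contains the unfolding and Section \ref{sec:unram} the calculations at unramified places. Section \ref{sec:poles} treats the ramified places, the poles, and base change.

\section{Unfolding}\label{sec:unfold}

Until Section \ref{subsec:bc} we assume the hypotheses of Theorem \ref{thm:B}. Since $\tau_v$ is unitary and generic, $|\chi_{i,v}|=|\cdot|^{\sigma}$ with $|\sigma|<1/2$. In particular $\chi_i$ has moderate growth.

\subsection{The global integral}

Let $\psi$ be the standard character of $F\backslash\A$. Additive groups carry self-dual measures, and $\cS$ denotes Schwartz--Bruhat functions. Put $G_k=\GL_k$ and $g^*=\tp g^{-1}$. Let $N_k$ be the upper unipotent subgroup, with the character $\psi(x)=\psi(\sum x_{i,i+1})$.

Let $H_k\subseteq G_k$ consist of the $h$ with $h_{ij}=0$ for $i\not\equiv j\pmod 2$. We write $h^\od$ and $h^\ev$ for the blocks of odd and even indices. The character $\psi$ is trivial on $N_k^H=N_k\cap H_k$. Put $\HH_k=H_k\times H_k$ and $\NN_k=N_k^H\times N_k^H$.

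Let $V_k$ and $V_k^*$ be the spaces of row and column vectors supported on the indices congruent to $k$ modulo 2. They have dimension $m=\lceil k/2\rceil$. Put $e_k=(0,\dots,0,1)\in V_k$, and let $p$ be the diagonal projector onto $V_k$, so that $H_k$ is the centralizer of $p$. An element $g=(g_1,g_2)\in\HH_k$ acts on $X_k=G_k\times V_k\times V_k$ and on $X_k^*=G_k\times V_k^*\times V_k^*$ by
\[(y,v_1,v_2)g=(g_1^{-1}yg_2^*,\ v_1g_1,\ v_2g_2),\qquad (y,b_1,b_2)g=(g_1^{-1}yg_2^*,\ g_1^{-1}b_1,\ g_2^{-1}b_2).\]
The isomorphism $\theta(y,b_1,b_2)=(y^*,\tp b_1,\tp b_2)$ from $X_k^*$ to $X_k$ satisfies $\theta(xg)=\theta(x)g^*$. On either space let $\iota$ transpose $y$ and exchange the two vectors. Then $\iota(xg)=\iota(x)(g_2,g_1)$. A fixed point of $\iota$ is called \emph{symmetric}.

For $y\in G_k$ put $p'=ypy^{-1}$, and let $R$ be the operator $v\mapsto vp'p$ on $V_k$. Call $y$ \emph{regular} if the eigenvalues of $R$ are distinct and nonzero and, for even $k$, different from 1. Call $(y,v_1,v_2)$ regular if in addition
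\[\det\,(v_1R^{i+j}y\,\tp v_2)_{0\le i,j<m}\ne0.\]
The regular locus $X_k^\reg$ is the nonvanishing set of an invariant function. Put $X_k^{*,\reg}=\theta^{-1}(X_k^\reg)$. The description of $y$ in the next lemma is familiar from the theory of linear periods \cite{jr}.

\begin{lemma}\label{lem:orbits}
Let $y\in G_k(F)$ be regular, and let $E$ be the commutant of $p$ and $p'$.
\begin{enumerate}
\item Over $\overline F$, the $\HH_k$-orbit of $y$ contains a direct sum of blocks $\mm111d$, with one further block $(1)$ if $k$ is odd. In each block the first index belongs to $V_k$ and the second does not.
\item The algebra $E$ is \'etale of dimension $m$, and has $F$ as a factor if $k$ is odd. The stabilizer of $y$ is $E^\times$, embedded by $t\mapsto(t,(y^{-1}ty)^*)$. On it, $\det g_1^\od=\Nm t$ and $\det(g_1^\od g_2^\od)=\det(g_1^\ev g_2^\ev)=1$.
\item The two copies of $V_k$ can be identified with $E$ so that $t$ acts by $(v_1,v_2)\mapsto(tv_1,t^{-1}v_2)$. The point $(y,v_1,v_2)$ is regular exactly when $v_1$ and $v_2$ are invertible.
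\end{enumerate}
The group $\HH_k$ acts freely on $X_k^\reg$, and each geometric orbit there contains a symmetric point.
\end{lemma}

\begin{proof}
The idempotent $p'$ determines $y$ up to right multiplication by $H_k$, and $g$ conjugates $p'$ by $g_1$. Work over $\overline F$. Let $v\in V_k$ be an eigenvector of $R$ with eigenvalue $\lambda$, and put $v'=vp'(1-p)$. Then
\[vp'=\lambda v+v',\qquad v'p'=(1-\lambda)(\lambda v+v').\]
If $\lambda\neq1$ then $v'\ne0$, since $p'$ is idempotent. If $k$ is odd, the images of $p$ and $p'$ meet, so $\lambda=1$ occurs, with $v'=0$. The $\lfloor k/2\rfloor$ nonzero vectors $v'$ are eigenvectors of $p'(1-p)$ with distinct eigenvalues, so they form a basis of $\ker p$.

Thus the row space is a sum of $m$ non-isomorphic simple modules for $p$ and $p'$, determined by the eigenvalues. The block $\mm111d$ has $\lambda=d/(d-1)$, which proves (1). For this normal form, $E$ consists of the matrices that are scalar on each block, and the stabilizer is $\{(t,t^{-1})\}$. The determinant defining regularity equals $\mathrm{disc}(R)\prod_iv_{1,i}v_{2,i}$. The other assertions follow; for the last one, use the stabilizer to arrange $v_1=v_2$.
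\end{proof}

By Luna's slice theorem, the affine variety $X_k^\reg$ is a principal $\HH_k$-bundle over its quotient. So there is a unique morphism $x\mapsto(h_x,h_x')$, defined over $F$, with $\iota(x)=x(h_x,h_x')$. Put $\delta(x)=\det(h_x^\od)^{-1}$. If $x=x_0g$ with $x_0$ symmetric, then $h_x=g_1^{-1}g_2$. Therefore $\delta$ is characterized by
\begin{equation}\label{eqn:delta}
\delta(xg)=\delta(x)\frac{\det g_1^\od}{\det g_2^\od},\qquad \delta(x)=1\ \text{ for symmetric }x.
\end{equation}
On $X_k^{*,\reg}$ we write $\delta$ for $1/(\delta\circ\theta)$. It is again characterized by (\ref{eqn:delta}).

We consider quasi-characters of $\HH_k(\A)$ of the form
\begin{equation}\label{eqn:xi}
\xi(g)=\chi_1(\det g_1^\od)\chi_2(\det g_2^\od)\,|\det(g_1^\od g_2^\od)|^{w'}\,|\det(g_1^\ev g_2^\ev)|^{w},\qquad w,w'\in\C.
\end{equation}
This class is stable under restriction to $\HH_{k-1}$, embedded in the upper left corner. It is also stable under multiplication by
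\[\nu_k(g)=|\det(g_1|V_k)\det(g_2|V_k)|\]
and by its inverse. For $\varphi\in\cS(X_k(\A))$ define
\[I_k(\varphi,\xi)=\sum_{x\in X_k^\reg(F)/\HH_k(F)}\chi_1(\delta(x))\int_{\HH_k(\A)}\varphi(xg)\xi(g)\,dg.\]
Since $\chi_1\chi_2$ is trivial on $F^\times$, equation (\ref{eqn:delta}) shows that each term depends only on the rational orbit. The same formula on $X_k^*$ defines $I_k^*$. The unfolded integral is
\[\cK_k(\varphi,\xi)=\int_{\NN_k(\A)\backslash\HH_k(\A)}\sum_{c\in F}\cW_c(g)\,\xi(g)\,dg,\]
where
\[\cW_c(g)=\int_{(N_k(\A)/N_k(F))^2}\ \sum_{\substack{y\in G_k(F)\\ y_{kk}=c}}\varphi\big((n_1y\,\tp n_2,e_k,e_k)g\big)\psi(n_1n_2)\,dn_1\,dn_2.\]
All of this applies equally to $\widetilde\tau$, with $\chi_i^{-1}$ in place of $\chi_i$.

\begin{lemma}\label{lem:conv}
The sums and integrals defining $I_k$ and $I_k^*$ converge absolutely. The function $|\xi|\sum_c|\cW_c|$ is integrable on $\NN_k(\A)\backslash\HH_k(\A)$.
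\end{lemma}

\begin{proof}
We use the usual heights on the adelic points of affine varieties. On the affine line, $\|a\|=\prod_v\max(1,|a_v|)$.

By Hilbert's Theorem 90, $X_k^\reg$ is covered by finitely many sets $Y=\{\Delta\ne0\}$, with $\Delta$ an invariant regular function on $X_k$, such that $Y\cong Y_0\times\HH_k$. Let $x\in Y_0(F)$ and $g\in\HH_k(\A)$. Then $\Delta(xg)\in F^\times$ has the same height as its inverse. Hence the height of $xg$ in $Y$, and with it $\|x\|_{Y_0}\|g\|$, is bounded by a power of its height in $X_k$. So $|\varphi(xg)|\ll_M(\|x\|_{Y_0}\|g\|)^{-M}$ for every $M$. Since $\chi_1\circ\delta$ and $\xi$ have moderate growth, the first assertion follows.

For the second, write $g_i=t_i\kappa_i$ with $t_i$ diagonal and $\kappa_i$ in the standard maximal compact subgroup. Let $a$ run over the $2k$ ideles given by the simple roots and the last entries of $t_1$ and $t_2$. Put $d=|\det t_1t_2|$. There is an $M_0$ such that for every $M$,
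\[\sum_c|\cW_c(g)|\ll_M\max(d,d^{-1})^{-M}\prod_a\|a^{-1}\|^{M_0}\|a\|^{-M}.\]
Indeed, the sum of a Schwartz function over $y$ is bounded by a fixed power of the height of $(t_1,t_2)$. The decay in $d$ comes from $|\det y|=1$, and the decay in the last entries comes from the variables $v_i$. The decay in the simple roots is the standard one for Whittaker coefficients, obtained from smoothness at the finite places and integration by parts at the others.

Now $\|a^{-1}\|=\|a\|/|a|$, and $d$ is a product of positive powers of the $|a|$. Thus $1/|a|\le\max(1,d^{-1})\prod_{a'}\|a'\|^k$. So the right-hand side decreases faster than any power of the height of $(t_1,t_2)$.
\end{proof}

\subsection{Summation over \'etale algebras}

The automorphy of $\tau$ enters through the following form of the Voronoi formula.

\begin{lemma}\label{lem:voronoi}
Let $E$ be a product of extensions of $F$ of degree at most $n/2$. For $\Phi\in\cS(\A_E^2)$ put
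\[\widehat\Phi(v_1,v_2)=\int\Phi(b_1,b_2)\psi(\tr(v_1b_1+v_2b_2))\,db.\]
Suppose that $\Phi=\Phi_u\otimes\Phi_{u'}\otimes\Phi^{u,u'}$ for finite places $u\ne u'$ of $F$, and that $\Phi_u$ and $\widehat\Phi_{u'}$ are supported on pairs of invertible elements. Then
\[\sum_{a\in E^\times}\chi_1(\Nm a)\int_{\A_E^\times}\Phi(t^{-1},at)\frac{\chi_1}{\chi_2}(\Nm t)\,d^\times t=\sum_{a\in E^\times}\chi_1(\Nm a)\int_{\A_E^\times}\widehat\Phi(at,t^{-1})\frac{\chi_1}{\chi_2}(\Nm t)\,d^\times t.\]
\end{lemma}

\begin{proof}
By linearity and continuity we may assume that $E$ is a field, and that $\Phi$ is factorizable and is a polynomial times a Gaussian at infinity. Let $\SL_2(\A_E)$ act on $\cS(\A_E^2)$ by the Weil representation of the form $x_1x_2$. By \cite[\S\S1, 3, 5, 6]{jl} there is an equivariant map $\Psi\mapsto W_\Psi$ to the Whittaker model of $\tau_E$ with
\[W_\Psi(\diag(a,1))=|a|^{1/2}\chi_1(\Nm a)\int_{\A_E^\times}\Psi(at,t^{-1})\frac{\chi_1}{\chi_2}(\Nm t)\,d^\times t.\]
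The construction is local, so it does not require $\chi_i$ to be automorphic. Take $\Psi(x_1,x_2)=\Phi(x_2,x_1)$. The element $w_0=\mm01{-1}0$ sends $\Psi$ to $\widehat\Phi$.

There is an automorphic form $\phi$ with Whittaker coefficient $W_\Psi$. If $\tau_E=\mu_1\boxplus\mu_2$ is not cuspidal, take a normalized Eisenstein series; it has no pole because $|\mu_1/\mu_2|=|\cdot|^\sigma$ with $|\sigma|<1$.

Let $P$ denote the average over a large compact open subgroup of the upper unipotent group at $u$. Let $P'$ be the analogous lower unipotent average at $u'$. The support conditions give $P\Psi=P'\Psi=0$, so we may replace $\phi$ by $(1-P)(1-P')\phi$. The constant term of $\phi$ then vanishes at $1$ and at $w_0$. The two sides of the lemma are the Fourier expansions of $\phi(1)=\phi(w_0)$.
\end{proof}

For a Schwartz function $\varphi$ on $X_k^*$, local or global, define a function on $X_k$ by
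\[\widehat\varphi(y,v_1,v_2)=\int\varphi(y,b_1,b_2)\psi(v_1b_1+v_2b_2)\,db_1\,db_2.\]

\begin{prop}\label{prop:fourier}
Let $k\le n$, and let $\varphi=\varphi_u\otimes\varphi_{u'}\otimes\varphi^{u,u'}\in\cS(X_k^*(\A))$ with $u\ne u'$ finite. Suppose that $\varphi_u$ and $\widehat\varphi_{u'}$ have regular support. Then $I_k^*(\varphi,\xi)=I_k(\widehat\varphi,\xi\nu_k)$.
\end{prop}

\begin{proof}
Replacing $y$ by $y^*$ transposes $R$, so the same regular $y$ occur on both sides. Fix one. Choose the identifications of Lemma \ref{lem:orbits}(3), and identify each copy of $V_k^*$ with $E$ by the trace form. We claim that there is a single $d\in F^\times$ with
\[\delta(y,v_1,v_2)=d\,\frac{\Nm v_1}{\Nm v_2},\qquad\delta(y,b_1,b_2)=d\,\frac{\Nm b_2}{\Nm b_1}.\]
This may be checked over $\overline F$. Translating $y$, or changing an identification, multiplies the two constants by the same number. So we may take $y$ in normal form, with its standard coordinates. With $d=1$, both formulas hold at symmetric points and transform correctly under the stabilizer of $y$. Every orbit of the stabilizer contains a symmetric point, which proves the claim.

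Put $\Phi_g(b_1,b_2)=\varphi((y,b_1,b_2)g)$. By Lemma \ref{lem:orbits}(2), $\xi$ restricts to $(\chi_1/\chi_2)\circ\Nm$ on $\A_E^\times$. Hence the orbit of $y$ contributes to $I_k^*(\varphi,\xi)$ the integral, over $\A_E^\times\backslash\HH_k(\A)$, of $\chi_1(d)\xi(g)$ times the left side of Lemma \ref{lem:voronoi} for $\Phi_g$. Since
\[\widehat{\Phi_g}(v_1,v_2)=\nu_k(g)\,\widehat\varphi((y,v_1,v_2)g),\]
the right side of the lemma gives its contribution to $I_k(\widehat\varphi,\xi\nu_k)$.
\end{proof}

\subsection{Unfolding calculation}

Let $k\ge2$. The function $c(y,v_1,v_2)=v_1y\,\tp v_2$ on $X_k$ is invariant. For a column $z$ of length $k-1$ put $\mathbf u(z)=\mm{1}{z}{}{1}$. Every such column is uniquely $z^++b$ with $\mathbf u(z^+)\in H_k$ and $b\in V_{k-1}^*$. For $c\neq0$ define $j_c:X_{k-1}^*\to X_k$ by
\[j_c(y',b_1,b_2)=\big(\mathbf u(b_1)\diag(y',c)\,\tp{\mathbf u(b_2)},\ e_k,\ e_k\big).\]
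The group $H_k$ is transitive on the nonzero vectors of $V_k$, and the stabilizer of $e_k$ is $H_{k-1}\ltimes\{\mathbf u(z^+)\}$. So $j_c$ identifies the level set of $c$ with the induced space $X_{k-1}^*\times^{\HH_{k-1}}\HH_k$.

Let $X_k^\circ$ be the set of regular points of the form $j_c(x')g$ with $x'$ regular. It is invariant, open, and dense. Put $X_1^\circ=X_1^\reg$. Since $j_c$ is equivariant and commutes with $\iota$, the characterization (\ref{eqn:delta}) gives
\begin{equation}\label{eqn:compat}
\delta(j_c(x'))=\delta(x')\qquad\text{whenever } j_c(x')\in X_k^\circ.
\end{equation}

Let $\omega$ run over the elements $\diag(1,\dots,1,t)\mathbf u(z^+)\kappa$, with $\kappa$ in the standard maximal compact subgroup of $H_k$, and put $d\omega=d^\times t\,dz^+\,d\kappa$. Using the Iwasawa decomposition, normalize Haar measures so that
\[\int_{H_k}f=\int_{H_{k-1}}\int f(h\omega)\,d\omega\,dh.\]
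Locally or globally, define
\[\varphi^c(x')=\iint\varphi\big(j_c(x')(\omega_1,\omega_2)\big)\,\xi(\omega_1,\omega_2)\,d\omega_1\,d\omega_2,\qquad D_c\varphi=\widehat{\varphi^c}.\]
For fixed $\kappa_1,\kappa_2$, the argument of $\varphi$ is a closed embedding in the remaining variables. Hence $\varphi^c$ and $D_c\varphi$ are Schwartz functions. When we iterate $D_c$, the character $\xi$ is replaced by $\xi\nu_{k-1}$ at each step.

We say that $\varphi\in\cS(X_k(\A))$ is \emph{adapted} to $\xi$ at distinct finite places $u_1,\dots,u_k$ if the following two conditions hold.
\begin{itemize}
\item It is the product of local functions $\varphi_{u_j}$ and a function at the other places.
\item For each $j$ and all nonzero $c_{j+1},\dots,c_k$, the function $D_{c_{j+1}}\cdots D_{c_k}\varphi_{u_j}$ is supported in $X_j^\circ(F_{u_j})$.
\end{itemize}
For $\varphi$ on $X_n$, define $\varphi^\vee$ on $X_n$ by $\varphi=\widehat{\varphi^\vee\circ\theta}$. Put $\xi^\vee=\xi^{-1}\nu_n$, which is of the form (\ref{eqn:xi}) for $\widetilde\tau$.

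\begin{theorem}\label{thm:unfold}
If $k\le n$ and $\varphi$ is adapted to $\xi$, then $I_k(\varphi,\xi)=\cK_k(\varphi,\xi)$. If $k=n$ and also $\varphi^\vee$ is adapted to $\xi^\vee$ at a disjoint set of places, then
\begin{equation}\label{eqn:duality}
\cK_n(\varphi,\xi)=\cK_n(\varphi^\vee,\xi^\vee).
\end{equation}
\end{theorem}

\begin{proof}
For $k=1$, both sides of the first identity equal $\sum_{y\in F^\times}\int\varphi((y,1,1)g)\xi(g)\,dg$. For $k\ge2$ we show that they satisfy the same recursion.

By the condition at $u_k$, only points of $X_k^\circ$ contribute to $I_k(\varphi,\xi)$. Likewise, only $x'$ with $j_c(x')\in X_k^\circ$ contribute to $I^*_{k-1}(\varphi^c,\xi)$. So (\ref{eqn:compat}) and Proposition \ref{prop:fourier}, applied at $u_k$ and $u_{k-1}$, give
\[I_k(\varphi,\xi)=\sum_{c\in F^\times}I^*_{k-1}(\varphi^c,\xi)=\sum_{c\in F^\times}I_{k-1}(D_c\varphi,\xi\nu_{k-1}).\]

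The condition at $u_k$ also gives $\cW_0=0$. For $c\ne0$, each $y$ with $y_{kk}=c$ is uniquely $\mathbf u(z_1)\diag(y',c)\,\tp{\mathbf u(z_2)}$. Combine the sum over $z_1,z_2$ with the integration over the last columns of $n_1,n_2$. This gives
\[\cW_c(g)=\int_{n'}\sum_{y'\in G_{k-1}(F)}\int_{b}\int_{z^+}\varphi\big(j_c(n_1'y'\,\tp n_2',b_1,b_2)\,\mathbf u(-z^+)g\big)\,\psi(e_{k-1}b_1+e_{k-1}b_2)\,\psi(n_1'n_2').\]
Here $n'\in(N_{k-1}(\A)/N_{k-1}(F))^2$, while $b$ and $z^+$ are pairs of adelic columns.

The integrals over $z^+$ and over $g\in\NN_k(\A)\backslash\HH_k(\A)$ combine into integrals over $h\in\NN_{k-1}(\A)\backslash\HH_{k-1}(\A)$ and over $(\omega_1,\omega_2)$. By Lemma \ref{lem:conv} we may integrate over $h$ last. For fixed $h$, everything else converges absolutely. The integral over $(\omega_1,\omega_2)$ produces $\varphi^c$, and the integral over $b$ then produces
\[\nu_{k-1}(h)\,(D_c\varphi)\big((n_1'y'\,\tp n_2',e_{k-1},e_{k-1})h\big).\]
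Therefore
\begin{equation}\label{eqn:recursion}
\cK_k(\varphi,\xi)=\sum_{c\in F^\times}\cK_{k-1}(D_c\varphi,\xi\nu_{k-1}).
\end{equation}
Each $D_c\varphi$ is adapted to $\xi\nu_{k-1}$, so the first identity follows by induction.

Finally, Proposition \ref{prop:fourier} and transport by $\theta$ give
\[I_n(\varphi,\xi)=I_n^*(\varphi^\vee\circ\theta,\xi\nu_n^{-1})=I_n(\varphi^\vee,\xi^\vee),\]
where the last term is formed with $\chi_1^{-1}$. Applying the first identity to both ends proves (\ref{eqn:duality}).
\end{proof}

\section{Unramified calculations}\label{sec:unram}

We introduce the local integrals and evaluate them on spherical data in Section \ref{subsec:spherical}. In Section \ref{subsec:aux} we construct the data for the auxiliary places. Throughout this section $F$ is a local field, and a group stands for its $F$-points.

\subsection{Spherical data}\label{subsec:spherical}

Identify $\pi$ with its $\psi$-Whittaker model. For a quasi-character $\eta$ of $H_n$, the Bump--Friedberg integral is
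\[Z(W,\Phi,\eta,s)=\int_{N_n^H\backslash H_n}W(h)\Phi(e_nh)\eta(h)|\det h|^s\,dh,\qquad W\in\pi,\ \Phi\in\cS(V_n).\]
It converges for $\mathrm{Re}(s)$ large. Put $\widetilde W(g)=W(w_ng^*)$, where $w_n$ is antidiagonal with alternating signs. Also put
\[\check\Phi(v)=\int\Phi(v')\psi(-v'\,\tp v)\,dv',\qquad\eta^\vee(h)=\eta(h)^{-1}|\det(h|V_n)|.\]
Suppose that $F$ is non-Archimedean and $\eta$ is unramified. Matringe (\cite[\S4]{mat}, \cite[Corollary 3.2]{mat2}) proves that the integrals are rational in $q^{-s}$, and that there is a nonzero rational function $\Gamma$, independent of $W$ and $\Phi$, with
\begin{equation}\label{eqn:localfe}
Z(\widetilde W,\check\Phi,\eta^\vee,-s)=\Gamma(\pi,\eta,s)\,Z(W,\Phi,\eta,s).
\end{equation}

From now on we fix $w\in\C$ and take $\xi=\xi_1\otimes\xi_2$, where $\xi_i(h)=\chi_i(\det h^\od)|\det h^\ev|^w$. Put $\epsilon=1/2$ for even $n$ and $\epsilon=0$ for odd $n$. Set
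\begin{align*}
\Lambda(s)&=L(s+\epsilon,\pi\times\tau)\,L(2s+w,\pi\times\tau,\wedge^2\times\Std),\\
\Lambda^\vee(s)&=L(1-s-\epsilon,\widetilde\pi\times\widetilde\tau)\,L(1-2s-w,\widetilde\pi\times\widetilde\tau,\wedge^2\times\Std).
\end{align*}

\begin{prop}\label{prop:spherical}
At a place outside $S$, with normalized spherical data and measures,
\[\prod_{i=1}^2Z(W,\Phi,\xi_i,s)=\Lambda(s),\qquad\prod_{i=1}^2Z(\widetilde W,\check\Phi,\xi_i^\vee,-s)=\Lambda^\vee(s).\]
\end{prop}

\begin{proof}
This is the calculation of \cite{bf}. On the diagonal torus, the square root of the Borel modulus of $G_n$ divided by the Borel modulus of $H_n$ is $|\det h^\od/\det h^\ev|^\epsilon$. Let $\alpha$ be the Satake parameter of $\pi$, and put $x=\chi_i(\varpi)q^{-s-\epsilon}$ and $y=q^{-s-w+\epsilon}$. Shintani's formula and Littlewood's identity give
\[Z(W,\Phi,\xi_i,s)=\sum_\lambda s_\lambda(\alpha)\,x^{\lambda_1+\lambda_3+\cdots}y^{\lambda_2+\lambda_4+\cdots}=\prod_j(1-x\alpha_j)^{-1}\prod_{j<l}(1-xy\alpha_j\alpha_l)^{-1}.\]
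For the second formula, replace $\alpha$ by $\alpha^{-1}$. The corresponding values are $x=\chi_i(\varpi)^{-1}q^{s+\epsilon-1}$ and $xy=\chi_i(\varpi)^{-1}q^{2s+w-1}$.
\end{proof}

There is a nondegenerate bilinear form on $\pi$ with $\langle\pi(g)W,W'\rangle=\langle W,\pi(\tp g)W'\rangle$. If $\pi(f)=\sum_j\langle\,\cdot\,,W_{2,j}\rangle W_{1,j}$ is a finite sum, put
\[B(f)=\sum_jW_{1,j}(1)W_{2,j}(1).\]
This is the Bessel distribution. For $f^g(y)=f(g_1^{-1}yg_2^*)$ we have $B(f^g)=\sum_jW_{1,j}(g_1)W_{2,j}(g_2)$. Define
\begin{equation}\label{eqn:J}
J(\varphi,s)=J_n(\varphi,B,\xi,s)=\int_{\NN_n\backslash\HH_n}B\big(y\mapsto\varphi((y,e_n,e_n)g)\big)\,\xi(g)|\det g_1g_2|^s\,dg.
\end{equation}
Then
\[J(f\otimes\Phi_1\otimes\Phi_2,s)=\sum_j\prod_iZ(W_{i,j},\Phi_i,\xi_i,s).\]
The same construction for $\widetilde\pi$ and $\xi^\vee$ is denoted $J^\vee$. For $\varphi=f\otimes\Phi_1\otimes\Phi_2$ it gives
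\[J^\vee(\varphi^\vee,s)=\sum_j\prod_iZ(\widetilde W_{i,j},\check\Phi_i,\xi_i^\vee,s).\]
At a place outside $S$, equation (\ref{eqn:localfe}) and Proposition \ref{prop:spherical} therefore show that for every $\varphi$,
\begin{equation}\label{eqn:Jfe}
J(\varphi,s)/\Lambda(s)=J^\vee(\varphi^\vee,-s)/\Lambda^\vee(s).
\end{equation}

\subsection{Auxiliary data}\label{subsec:aux}

Here $F$ is non-Archimedean, with integers $\cO$, and $\psi$, $\pi$, and $\xi$ are unramified. Nothing else about $\xi$ is used, so the next result applies to $\widetilde\pi$ and $\xi^\vee$ as well.

\begin{prop}\label{prop:aux}
For each $1\le k\le n$ there is a $\varphi\in\cS(X_n)$ with the following properties.
\begin{enumerate}
\item The function $|\det y|$ is constant on the support of $\varphi$.
\item Every $D_{c_{k+1}}\cdots D_{c_n}\varphi$ is supported in $X_k^\circ$.
\item The integral $J(\varphi,s)$ is not identically zero.
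\end{enumerate}
\end{prop}

We first need another orbit calculation.

\begin{lemma}\label{lem:flags}
Let $H_k$ act on the pairs consisting of a complete flag in $F^k$ and a vector $v\in V_k$. There is a Zariski open orbit with trivial stabilizer. Every other pair is fixed by a subgroup $\{1+(t-1)\varepsilon:t\in F^\times\}$ of $H_k$, where $\varepsilon$ is a nonzero idempotent.
\end{lemma}

\begin{proof}
By the classification of $H_k$-orbits on flags \cite[\S3.1]{mat}, $F^k$ is a direct sum of $p$-stable lines and planes $M_i$, compatible with the flag. Each plane has a basis $x_i\in V_k$, $x_i'\in\ker p$, and the flag cuts out on it the line through $x_i+x_i'$. If $M_i$ is a line in $V_k$, let $x_i$ span it and put $x_i'=0$. Let $a_i$ be the first step of the flag that meets $M_i$, and $b_i$ the first step that contains it.

If $v$ has zero component in some $M_i$, take $\varepsilon$ to be the projection $\mathrm{pr}_i$ onto $M_i$. Otherwise no $M_i$ lies in $\ker p$, and we may assume $v=\sum x_i$.

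Suppose that $a_j<a_i$ and $b_j<b_i$ for some $i,j$. Let $\rho$ send $x_i$ to $x_j$, send $x_i'$ to $x_j'$ if $M_i$ is a plane, and kill the other summands. It commutes with $p$ and preserves the flag. We may take $\varepsilon=\mathrm{pr}_j-\rho$, an idempotent that kills $v$.

In the remaining case the intervals $[a_i,b_i]$ are nested, so they are the intervals $[i,k+1-i]$. This is a single orbit. A map between two different summands that respects $p$ and the flag is zero, and such an endomorphism of $M_i$ is scalar. Hence the stabilizer is trivial. Since $\dim H_k=\binom k2+\dim V_k$, the orbit is open.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:aux}]
Let $K_r$ be the principal congruence subgroup of $G_n(\cO)$ of level $r\ge1$. Let $T$ be the diagonal torus and $\overline B_k$ the lower Borel subgroup of $G_k$. Let $U$ be the upper unipotent radical of the parabolic with Levi $G_k\times\GL_1^{n-k}$. The letter $C$ stands for various nonzero constants.

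\emph{Step 1: lifting from $X_k$ to $X_n$.} Let $\varphi'\in\cS(X_{l-1})$ be $\HH_{l-1}(\cO)$-invariant, write $\varphi'=\widehat{\varphi''}$, and let $\beta\in\cS(F^\times)$. Define $L_\beta\varphi'\in\cS(X_l)$ by
\[(L_\beta\varphi')(j_c(x')\kappa)=\beta(c)\varphi''(x'),\qquad\kappa\in\HH_l(\cO),\]
and by zero elsewhere. Only unit $t$ and integral $z^+$ contribute to $(L_\beta\varphi')^c$. Hence
\[D_cL_\beta\varphi'=C\beta(c)\varphi'.\]

Formula (\ref{eqn:J}) defines a formal Laurent series $J_l(\varphi,B',\xi,s)$ in $q^{-s}$ for any distribution $B'$ on $G_l$ with the same $\psi$-equivariance as $B$. On the open set $y_{ll}\ne0$, such a distribution is given by integrating $\mathbf u(z_1)\diag(y',c)\,\tp{\mathbf u(z_2)}$ over $z_1,z_2$ against $\psi$, and then applying a distribution $B^\flat$ in $(y',c)$. Put $B'_\beta(f')=B^\flat(f'\otimes\beta)$. The calculation of (\ref{eqn:recursion}), with $B^\flat$ in place of the integral over $n'$ and the sum over $y'$ and $c$, gives
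\[J_l(L_\beta\varphi',B',\xi,s)=C\,J_{l-1}(\varphi',B'_\beta,\xi\nu_{l-1},s).\]

Now take $\gamma_1,\gamma_2\in N_k(\cO)$ and $v_1,v_2\in V_k(\cO)$. Take $a=\varpi^\lambda\in T$ with $\lambda_1\ge\dots\ge\lambda_n$. Let $\Phi_i$ be the indicator function of $v_i+\varpi^rV_k(\cO)$, and let $f$ be that of $\gamma_1K_raK_r\,\tp\gamma_2$. We have
\[K_raK_r=(N_n\cap K_r)\,a\,(T\cap K_r)\,\tp{(N_n\cap K_r)}.\]
Thus, in the coordinates $u_1\diag(y',c_{k+1},\dots,c_n)\,\tp u_2$ with $u_i\in U$, the function $f$ is a product of indicator functions. They are those of $U\cap K_r$ in $u_1$ and $u_2$, a function $f_k(y')$, and functions $\beta_l(c_l)$.

Let $\varphi$ be obtained by averaging $f_k\otimes\Phi_1\otimes\Phi_2$ over $\HH_k(\cO)$ and applying $L_{\beta_{k+1}},\dots,L_{\beta_n}$. It satisfies (1). It satisfies (2) if $f_k\otimes\Phi_1\otimes\Phi_2$ is supported in $X_k^\circ$.

If $h\in G_k$ and $e_kh$ is integral, then $\psi$ is trivial on $h(U\cap K_r)h^{-1}$, a group of volume $C|\det h|^{n-k}$. It follows that
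\begin{equation}\label{eqn:reduced}
J(\varphi,s)=C\int_{\NN_k\backslash\HH_k}B(f^h)\prod_{i=1}^2\Phi_i(e_kh_i)\,\eta_i(h_i)|\det h_i|^s\,dh,
\end{equation}
where the $\eta_i$ are unramified quasi-characters of $H_k$ that do not depend on the data.

\emph{Step 2: the support.} Choose a nonzero regular function $\Delta$ on $X_k$ that vanishes outside $X_k^\circ$. For $t$ diagonal and $n_i\in N_k$, expand
\[\Delta(n_1t\,\tp n_2,v_1,v_2)=\sum_\alpha t^\alpha\Delta_\alpha(n_1,n_2,v_1,v_2).\]
There is a nonempty open cone $\mathcal C$ of dominant $\lambda$ on which a single $\alpha_0$ minimizes $\langle\alpha,\lambda\rangle$ among the $\alpha$ with $\Delta_\alpha\ne0$.

Integral points are Zariski dense. So we can choose $\gamma_i,v_i$ such that $\Delta_{\alpha_0}(\gamma_1,\gamma_2,v_1,v_2)\ne0$ and both pairs $(\overline B_k\gamma_i^{-1},v_i)$ lie in the open orbit of Lemma \ref{lem:flags}. Take $r$ large, and then $\lambda$ deep in $\mathcal C$. The term $\alpha_0$ strictly dominates on the support of $f_k\otimes\Phi_1\otimes\Phi_2$, so (2) holds.

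\emph{Step 3: nonvanishing in one variable.} Fix $s$ of large real part. Define linear forms on $\pi^{K_r}$ by
\[\ell_i(W)=\int_{N_k^H\backslash H_k}W(h\gamma_i)\Phi_i(e_kh)\eta_i(h)|\det h|^s\,dh.\]
Since $\pi$ is unramified and generic, $\pi\cong\Ind_{\overline B_n}^{G_n}\mu$ for every ordering $\mu$ of its inducing characters. Let $\phi_\mu$ be the $K_r$-invariant section supported on $\overline B_nK_r$ with $\phi_\mu(1)=1$, and let $W_\mu$ be its Jacquet integral. We claim that $\ell_i(W_\mu)\ne0$ for all $i$ and $\mu$, provided that $s$ avoids a countable set and $r$ is large.

The restriction $\phi_\mu'$ of $\phi_\mu$ to $G_k$ is the analogous section of an irreducible unramified principal series $\sigma$. For $g\in G_k$ with $e_kg$ integral, integrating over $U$ shows that $W_\mu(g)$ is $C|\det g|^{n-k}$ times the Jacquet integral of $\phi'_\mu$. So $\ell_i(W_\mu)$ is the value of a Bump--Friedberg integral for $\sigma$ on $\sigma(\gamma_i)\phi_\mu'\otimes\Phi_i$.

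That integral is an equivariant distribution on $\overline B_k\backslash G_k\times V_k$. It is nonzero by Proposition \ref{prop:ram} below, or directly if $k=1$. The character $|\det|^s$ restricts to $|t|^{s\,\mathrm{rank}(\varepsilon)}$ on the subgroups in Lemma \ref{lem:flags}. Hence, for $s$ outside a countable set, no orbit except the open one carries a distribution with this equivariance. By \cite[\S6]{bz}, the restriction of our distribution to the open orbit is nonzero. For large $r$ we conclude that
\[\ell_i(W_\mu)=C\int_{H_k}\phi_\mu'(\gamma_i^{-1}h\gamma_i)\,\Phi_i(v_ih)\,\eta_i(h)|\det h|^{s+n-k}\,dh.\]
The integrand is then the indicator function of a neighborhood of $1$. This proves the claim.

\emph{Step 4: the choice of $a$.} Let $U_a$ be the Hecke operator $[K_raK_r]$ on $\pi^{K_r}$. It is self-adjoint for $\langle\ ,\ \rangle$. Let $W_*\in\pi^{K_r}$ satisfy $\langle W_*,\cdot\,\rangle=\ell_2$. Equation (\ref{eqn:reduced}) says that
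\[J(\varphi,s)=C\,\ell_1(U_aW_*).\]

By Casselman \cite[\S4]{cas}, $\pi^{K_r}=M\oplus M'$, where $U_a$ kills $M'$ for deep $\lambda$ and $M$ maps isomorphically onto the Jacquet module $\pi_{N_n}$. On $M$, the $U_a$ give the action of $T$, twisted by the modulus character.

Each $W_\mu$ is a joint eigenvector, with eigenvalues $\phi_\mu(a)\ne0$. Every joint eigenvector in $M$ is a multiple of some $W_\mu$. Indeed, by Casselman's pairing and Frobenius reciprocity, an eigenspace is a space of maps from $\widetilde\pi$ to an irreducible principal series, so it has dimension at most one.

We have $\langle U_aW_*,W_\mu\rangle=\phi_\mu(a)\ell_2(W_\mu)\ne0$ for all $a$. So the component $W_*^M$ of $W_*$ in $M$ is nonzero. The $T$-module it generates contains some $W_\mu$, on which $\ell_1$ is nonzero. Thus $\lambda\mapsto\ell_1(U_aW_*^M)$ extends to a nonzero exponential polynomial on $\Z^n$. It cannot vanish at all lattice points of a translate of $\mathcal C$. Hence (3) holds for some $\lambda$ allowed by Step 2.
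\end{proof}

\section{Poles of $L$-functions and base change}\label{sec:poles}

\subsection{Ramified and Archimedean places}

As in \cite[\S4]{ps}, we use the theorem of Dixmier and Malliavin to control the Archimedean integrals.

\begin{prop}\label{prop:ram}
Let $n\ge2$, and let $\pi$ be an irreducible generic representation of $G_n$ over a local field, unitary if the field is Archimedean. Given $\eta$ and $s_0$, there is a finite sum $\sum_jZ(W_j,\Phi_j,\eta,s)$ that extends to an entire function and is nonzero at $s_0$.
\end{prop}

\begin{proof}
Let $\overline U\subseteq H_n$ consist of the matrices $\tp{\mathbf u(z^+)}$. Almost every element of $N_n^H\backslash H_n$ is $zh\overline u$, with $z$ scalar, $h\in H_{n-1}$, and $\overline u\in\overline U$. Take $\Phi(ze_n\overline u)=\beta(z)\alpha(\overline u)$, where $\beta$ and $\alpha$ are smooth and compactly supported on $F^\times$ and $\overline U$. Then
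\[Z(W,\Phi,\eta,s)=\int_{F^\times}\beta(z)\,(\omega_\pi\eta)(z)\,|z|^{ns}\,d^\times z\ \int_{N_{n-1}^H\backslash H_{n-1}}(\pi(\alpha)W)(h)\,\eta'(h)|\det h|^s\,dh,\]
where $\eta'$ is $\eta$ times a modulus character. The first factor is entire and can be made nonzero at $s_0$.

Every smooth vector is a finite sum of vectors $\pi(\alpha)W$. This is clear at a finite place and is \cite{dm} otherwise. The restrictions of Whittaker functions to $G_{n-1}$ include all smooth $\psi$-equivariant functions with compact support modulo $N_{n-1}$; see \cite[\S5]{bz} and \cite[Proposition 5]{jac2}. A bump function near $1$ makes the second factor entire and nonzero at $s_0$.
\end{proof}

\subsection{Isolation of $\pi$}

We return to the number field $F$. Choose a set $\Sigma=\{u_1,\dots,u_n,u_1',\dots,u_n'\}$ of $2n$ distinct places outside $S$. Define $\varphi=\otimes\varphi_v$ as follows.
\begin{itemize}
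\item At $u_k$, let $\varphi_{u_k}$ be given by Proposition \ref{prop:aux} for $k$, $\pi$, and $\xi$.
\item At $u_k'$, let $\varphi_{u_k'}^\vee$ be given by Proposition \ref{prop:aux} for $k$, $\widetilde\pi$, and $\xi^\vee$.
\item At $v\in S$, choose any smooth vectors $W_{i,v}$ and Schwartz functions $\Phi_{i,v}$. Put $\varphi_v=f_v\otimes\Phi_{1,v}\otimes\Phi_{2,v}$, where $\pi_v(f_v)=\langle\,\cdot\,,W_{2,v}\rangle W_{1,v}$. At an Archimedean place such a Schwartz function $f_v$ exists by \cite[\S11.8]{wal}.
\item Elsewhere, use spherical data.
\end{itemize}
By (\ref{eqn:Jfe}), every factor of
\[Q(s)=\prod_{u\in\Sigma}\frac{J(\varphi_u,s)}{\Lambda_u(s)}=\prod_{u\in\Sigma}\frac{J^\vee(\varphi_u^\vee,-s)}{\Lambda_u^\vee(s)}\]
is a nonzero rational function of $q_u^{-s}$.

\begin{prop}\label{prop:entire}
The two functions
\[Q(s)\Lambda^S(s)\prod_{v\in S}\prod_{i=1}^2Z(W_{i,v},\Phi_{i,v},\xi_{i,v},s),\qquad Q(s)\Lambda^{\vee,S}(s)\prod_{v\in S}\prod_{i=1}^2Z(\widetilde W_{i,v},\check\Phi_{i,v},\xi^\vee_{i,v},-s),\]
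defined in a right and a left half-plane respectively, are restrictions of one entire function.
\end{prop}

\begin{proof}
The function $\varphi$ is a finite sum of tensors $f\otimes\Phi_1\otimes\Phi_2$ that agree outside $\Sigma$. We suppress this sum in the notation.

We use \cite[Theorem 1.1 and \S3]{blzz}, which applies to $\pi$ by the Jacquet--Shalika classification. At any fixed level it gives a multiplier $f\mapsto f'$ of the Schwartz algebra with two properties. First, $\pi(f')=\pi(f)$. Second, $f'$ maps the $L^2$ spectrum with central character $\omega_\pi$ into the cusp forms nearly equivalent to $\pi$, that is, into $\pi$. The multiplier is built from Archimedean multipliers and spherical Hecke operators outside a prescribed finite set. So we may assume that it does not act at $\Sigma$. Thus
\[\int_{F^\times\backslash\A^\times}\sum_{y\in G_n(F)}f'(zg_1^{-1}yg_2^*)\,\omega_\pi(z)\,dz=\sum_j\phi_{1,j}(g_1)\phi_{2,j}(g_2),\]
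a finite sum with $\phi_{i,j}\in\pi$. Its Whittaker coefficient $\sum_jW_{1,j}(g_1)W_{2,j}(g_2)$ is a nonzero constant times $\prod_vB_v(f_v^g)$.

By weak approximation, $F^\times\backslash\A^\times$ has a fundamental domain $\mathcal D$ whose components at $\Sigma$ lie in an arbitrarily small open subgroup. We take it to be $\R_{>0}$ times a relatively compact set. For $\rho\in C_c^\infty(\R_{>0})$, define the Schwartz function
\[f_\rho(y)=\rho(|\det y|)\int_{\mathcal D}f'(zy)\,\omega_\pi(z)\,dz.\]
Let $\varphi_\rho$ be obtained from $\varphi$ by replacing $f$ with $f_\rho$. By the choice of $\mathcal D$ and Proposition \ref{prop:aux}(1), it has the same factors at $\Sigma$ as $\varphi$. Hence (\ref{eqn:duality}) holds for $\varphi_\rho$.

The Whittaker coefficient of $g\mapsto\phi_{i,j}(g^*)$ is $\widetilde W_{i,j}$. So (\ref{eqn:duality}) reads
\begin{align*}
&\int\sum_j\prod_iW_{i,j}(g_i)\Phi_i(e_ng_i)\xi_i(g_i)\ \rho(|\det g_1g_2|^{-1})\,dg\\
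&\qquad=\int\sum_j\prod_i\widetilde W_{i,j}(g_i)\check\Phi_i(e_ng_i)\xi^\vee_i(g_i)\ \rho(|\det g_1g_2|)\,dg,
\end{align*}
where both integrals are over $\NN_n(\A)\backslash\HH_n(\A)$.

The two sides therefore define the same Radon measure $\mathfrak m$ on $\R_{>0}$. By the left side and the usual estimates for Whittaker functions, $\int x^{-s}\,d\mathfrak m(x)$ converges absolutely in a right half-plane. By the right side, it does so in a left half-plane. It thus converges for all $s$ and is entire. In the two half-planes it factors over the places of $F$. By Proposition \ref{prop:spherical}, it equals there the two stated functions, up to a common nonzero constant.
\end{proof}

\subsection{Poles of $L$-functions}

The following is the precise form of Theorem \ref{thm:B}.

\begin{theorem}\label{thm:main}
Under the hypotheses of Theorem \ref{thm:B}, the function $L^S(s,\pi\times\tau,\wedge^2\times\Std)$ is meromorphic on $\C$ with finitely many poles. For $v\in S$ and $\eta=\xi_{i,v}$, the local integrals are meromorphic and satisfy (\ref{eqn:localfe}) with a nonzero meromorphic $\Gamma$. Taking $w=0$, define local factors by
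\[\gamma_v(2s)=\frac{\Gamma(\pi_v,\xi_{1,v},s)\,\Gamma(\pi_v,\xi_{2,v},s)}{\gamma(s+\epsilon,\pi_v\times\tau_v,\psi_v)}.\]
They depend only on $\pi_v$, $\tau_v$, and $\psi_v$, and
\[L^S(s,\pi\times\tau,\wedge^2\times\Std)=\prod_{v\in S}\gamma_v(s)\cdot L^S(1-s,\widetilde\pi\times\widetilde\tau,\wedge^2\times\Std).\]
\end{theorem}

\begin{proof}
The identity of Proposition \ref{prop:entire} is linear in each $W_{i,v}\otimes\Phi_{i,v}$. Applying Proposition \ref{prop:ram} at every $s_0$, we find that $Q(s)\Lambda^S(s)$ is entire. So $\Lambda^S$ is meromorphic, and its poles lie in finitely many cosets of the groups $(2\pi i/\log q_u)\Z$ with $u\in\Sigma$.

Repeat this with a second set $\Sigma$ whose residue characteristics all differ from those of the first. A coset from the first collection meets one from the second in at most one point. Hence $\Lambda^S$ has finitely many poles for each fixed $w$.

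The Rankin--Selberg $L$-function $L^S(s+\epsilon,\pi\times\tau)$ is meromorphic, with a countable set $\mathcal N$ of zeros. Dividing by it, we see that $L^S(s,\pi\times\tau,\wedge^2\times\Std)$ is meromorphic. Moreover, for every $w$, all but finitely many of its poles lie in $w+2\mathcal N$. We can choose two values of $w$ for which these sets are disjoint, so the poles are finite in number. The same holds for $\widetilde\pi\times\widetilde\tau$.

Now vary one pair $(W_{i,v},\Phi_{i,v})$ in Proposition \ref{prop:entire}, and choose the others by Proposition \ref{prop:ram}. Doing this on each side shows that all the local integrals are meromorphic. Comparing the two sides then shows that the ratio in (\ref{eqn:localfe}) is nonzero and independent of the data. Cancelling $Q$ gives
\[\Lambda^S(s)=\Lambda^{\vee,S}(s)\prod_{v\in S}\prod_{i=1}^2\Gamma(\pi_v,\xi_{i,v},s).\]
Set $w=0$ and divide by the functional equation of $L^S(s+\epsilon,\pi\times\tau)$.
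\end{proof}

Identifying $\gamma_v$ with the Artin $\gamma$-factor is a purely local question about the Bump--Friedberg factors $\Gamma$. Their comparison with Artin factors is the subject of the recent preprint \cite{lbf}, which we have not used.

\subsection{Base change in degree at most four}\label{subsec:bc}

The next proposition supplies the hypothesis of Theorem \ref{thm:B} for $n\le9$, and so completes the proof of Theorem \ref{thm:A}.

\begin{prop}\label{prop:bc}
Let $\tau$ be as in Theorem \ref{thm:A}. Then $\tau$ has base change to every extension $E/F$ of degree at most four.
\end{prop}

\begin{proof}
Base change for $\GL_2$, compatible with parameters at all places, is known for cyclic extensions \cite{lan2} and for cubic extensions \cite{jpss}. It is also known for quartic extensions whose Galois closure has group $A_4$ \cite[\S3]{wang}. See \cite[\S2]{wang} for the compatibility at all places. A quartic extension with a quadratic subfield is a cyclic tower. So we may assume that the Galois closure $L$ of $E/F$ has group $S_4$. The base change $\tau_L$ exists since $S_4$ is solvable.

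Suppose first that $\tau_L$ is not cuspidal. In a tower of cyclic extensions of prime degree from $F$ to $L$, the last cuspidal base change of $\tau$ is dihedral. It thus comes from an irreducible representation of the Weil group with solvable image. That representation is Galois invariant, so it extends one step down the tower. The extension is automorphic by Langlands and Tunnell \cite{lan2,tun}. By the description of the fibers of cyclic base change, a twist of it corresponds to the base change of $\tau$ at that step. Continuing down, we find that $\tau$ comes from a representation of the Weil group with solvable image. Its restriction to $E$ is again automorphic by \cite{lan2,tun}, and gives $\tau_E$.

Now suppose that $\tau_L$ is cuspidal. We follow Tunnell's argument. Let $F_2$ be the quadratic subfield of $L$ and let $F_3$ be a cubic one. The extension $EF_2/F_2$ is of type $A_4$, so $\tau_{EF_2}$ exists. It is cuspidal and invariant under $\Gal(EF_2/E)$. It therefore descends to a cuspidal representation $\tau'$ over $E$.

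Since $\Gal(L/F_3)$ is a 2-group, $\tau_{EF_3}$ exists. Since $EF_3/E$ is cubic, $\tau'_{EF_3}$ exists. Both have base change $\tau_L$ along the quadratic extension $L/EF_3$, so they differ at most by its quadratic character. That character is the restriction of the character of $EF_2/E$. After twisting $\tau'$, we may assume that $\tau'_{EF_3}\cong\tau_{EF_3}$.

Every element of $\Gal(L/E)\cong S_3$ fixes either $EF_2$ or a conjugate of $EF_3$. Hence, at each place of $E$, the parameter of $\tau'$ has the same trace on the Weil group as $(\chi_{1,v}\circ\Nm)\oplus(\chi_{2,v}\circ\Nm)$. The ratio of these two characters has exponent of absolute value less than one, so there is no monodromy. Therefore $\tau'=\tau_E$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{bz} I.~N. Bernstein and A.~V. Zelevinsky, \emph{Representations of the group $GL(n,F)$, where $F$ is a non-Archimedean local field}, Russian Math. Surveys 31 (1976).
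\bibitem{bp} R.~Beuzart-Plessis, \emph{A new proof of the Jacquet--Rallis fundamental lemma}, Duke Math. J. 170 (2021).
\bibitem{blzz} R.~Beuzart-Plessis, Y.~Liu, W.~Zhang, and X.~Zhu, \emph{Isolation of cuspidal spectrum, with application to the Gan--Gross--Prasad conjecture}, Ann. of Math. 194 (2021).
\bibitem{bf} D.~Bump and S.~Friedberg, \emph{The exterior square automorphic $L$-functions on $GL(n)$}, Festschrift in honor of I.~I. Piatetski-Shapiro, Part II, Weizmann, 1990.
\bibitem{bfg} D.~Bump, S.~Friedberg, and D.~Ginzburg, \emph{Rankin--Selberg integrals in two complex variables}, Math. Ann. 313 (1999).
\bibitem{cas} W.~Casselman, \emph{Introduction to the theory of admissible representations of $p$-adic reductive groups}, notes, 1995.
\bibitem{dm} J.~Dixmier and P.~Malliavin, \emph{Factorisations de fonctions et de vecteurs ind\'efiniment diff\'erentiables}, Bull. Sci. Math. 102 (1978).
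\bibitem{gar} H.~Garland, \emph{On extending the Langlands--Shahidi method to arithmetic quotients of loop groups}, arXiv:1009.4507.
\bibitem{gghl} J.~R. Getz, M.~Gu, C.-H. Hsu, and S.~Leslie, \emph{On triple product $L$-functions and the fiber bundle method}, preprint, 2025.
\bibitem{her} P.~E. Herman, \emph{The functional equation and beyond endoscopy}, arXiv:1208.5783.
\bibitem{ike} T.~Ikeda, \emph{On the lifting of elliptic cusp forms to Siegel cusp forms of degree $2n$}, Ann. of Math. 154 (2001).
\bibitem{jac} H.~Jacquet, \emph{Smooth transfer of Kloosterman integrals}, Duke Math. J. 120 (2003).
\bibitem{jac2} H.~Jacquet, \emph{Distinction by the quasi-split unitary group}, Israel J. Math. 178 (2010).
\bibitem{jl} H.~Jacquet and R.~P. Langlands, \emph{Automorphic forms on $GL(2)$}, Lecture Notes in Math. 114, Springer, 1970.
\bibitem{jpss} H.~Jacquet, I.~I. Piatetski-Shapiro, and J.~Shalika, \emph{Rel\`evement cubique non normal}, C. R. Acad. Sci. Paris 292 (1981).
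\bibitem{jr} H.~Jacquet and S.~Rallis, \emph{Uniqueness of linear periods}, Compositio Math. 102 (1996).
\bibitem{lan} R.~P. Langlands, \emph{Euler products}, Yale University Press, 1971.
\bibitem{lan2} R.~P. Langlands, \emph{Base change for $GL(2)$}, Ann. of Math. Studies 96, 1980.
\bibitem{mat} N.~Matringe, \emph{On the local Bump--Friedberg $L$-function}, arXiv:1301.0350.
\bibitem{mat2} N.~Matringe, \emph{On the local Bump--Friedberg $L$ function II}, arXiv:1411.6046.
\bibitem{ps} A.~Pollack and S.~Shah, \emph{A multivariate integral representation on $\GL_2\times\GSp_4$ inspired by the pullback formula}, arXiv preprint, 2017.
\bibitem{sak} Y.~Sakellaridis, \emph{Beyond endoscopy for the relative trace formula II: global theory}, arXiv:1402.3524.
\bibitem{sha} F.~Shahidi, \emph{On the Ramanujan conjecture and finiteness of poles for certain $L$-functions}, Ann. of Math. 127 (1988).
\bibitem{sha2} F.~Shahidi, \emph{Infinite dimensional groups and automorphic $L$-functions}, Pure Appl. Math. Q. 1 (2005).
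\bibitem{tun} J.~Tunnell, \emph{Artin's conjecture for representations of octahedral type}, Bull. Amer. Math. Soc. 5 (1981).
\bibitem{wal} N.~Wallach, \emph{Real reductive groups II}, Academic Press, 1992.
\bibitem{wang} J.~Wang, \emph{Strong Artin conjecture for generalized octahedral representations in $\GL_3$}, arXiv:2609.38231.
\bibitem{zha} W.~Zhang, \emph{Fourier transform and the global Gan--Gross--Prasad conjecture for unitary groups}, Ann. of Math. 180 (2014).
\bibitem{lbf} \emph{On local Bump--Friedberg integrals}, arXiv:2612.07014.
\end{thebibliography}

\end{document}
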